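\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\zS}{\zeta^{\mathcal S}}
\newcommand{\tY}{\widetilde Y}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[$q$-supercongruences for multiple $q$-harmonic sums]{All $q$-supercongruences for multiple $q$-harmonic sums: a $q$-analog of the refined Kaneko--Zagier conjecture}
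\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a $q$-analog of the refined Kaneko--Zagier conjecture. For every $m\ge1$, the algebra of multiple $q$-harmonic sums modulo $[p]_q^m$ is isomorphic to $\cR[u]/(u^m)$, where $\cR$ arises from the algebra of multiple $q$-zeta values by identifying each Eisenstein series $E_k$ with $p^k$. This turns every congruence for these sums, of any weight and depth, into an identity of $q$-series, and conversely. We deduce the $q$-analog of Rosen's lifting conjecture: each linear congruence modulo $[p]_q$ lifts to all powers of $[p]_q$. We also show that a congruence valid for all large primes holds, modulo the same power of the $n$th cyclotomic polynomial, for every $n$.
\end{abstract}

\maketitle

\section{Introduction}

An index is a tuple $\bs=(s_1,\ldots,s_l)$ of positive integers, and its weight is $w(\bs)=s_1+\cdots+s_l$. With $[k]_q=(1-q^k)/(1-q)$, the associated multiple $q$-harmonic sum and its rescaled form are
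$$
H_n^q(\bs)=\sum_{1\le k_1<\cdots<k_l\le n}\ \prod_{i=1}^l\frac{q^{(s_i-1)k_i}}{[k_i]_q^{s_i}},
\qquad
h_n(\bs)=\frac{H_{n-1}^q(\bs)}{(1-q)^{w(\bs)}}.
$$
Both equal $1$ for the empty index. Non-strict sums, and sums with numerators $q^{t_ik_i}$ where $0\le t_i<s_i$, are linear combinations of these. Congruences are understood in the localization of $\Q[q]$ at the cyclotomic polynomial $\Phi_n(q)$. For a prime $p$ we have $\Phi_p(q)=[p]_q$.

Call $\bs$ admissible if it is empty or $s_l\ge2$. Then $h_n(\bs)$ converges for $|q|<1$ to the multiple $q$-zeta value $\zeta_q(\bs)\in\Q[[q]]$ of Bradley \cite{Br} and Zhao \cite{Zh07}. Let $\cZ_k$ be the $\Q$-span of those of weight at most $k$. The union $\cZ$ of the $\cZ_k$ is a filtered algebra. It contains the Eisenstein series $E_2,E_4,E_6$, normalized to have constant term $1$.

The study of $H^q_{p-1}(\bs)$ modulo powers of $[p]_q$ began with the Wolstenholme type congruences of Andrews \cite{An} and of Shi and Pan \cite{SP}. Dilcher \cite{Di} treated depth one, and Zhao \cite{Zh13} treated repeated arguments. Hessami Pilehrood, Hessami Pilehrood and Tauraso \cite{HHT} obtained duality relations and evaluations for strings of ones, twos and threes. Their cyclic sum conjecture was recently settled by Maesaka \cite{Ma}. Further dualities, and congruences modulo all powers of $[p]_q$, are due to Bachmann, Takeyama and Tasaka \cite{BTT}, Takeyama and Tasaka \cite{TT} and Ishida \cite{Is}. These papers construct families of congruences, while \cite{BTT,TT} also count relations numerically. Our aim is to characterize all of them.

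For $q=1$ the expected answer is well known. Kaneko and Zagier \cite{KZ} conjecture that multiple harmonic sums modulo $p$ form an algebra isomorphic to that of multiple zeta values modulo $\zeta(2)$, each sum being sent to a symmetric multiple zeta value. The refined conjecture \cite{Ja,Ro19,OSY} extends this to all powers of $p$. Rosen's lifting conjecture \cite{Ro15} asserts that every congruence is the truncation of a $p$-adic identity. These conjectures are open. Seki \cite{Se} derives them from linear independence hypotheses. We prove their $q$-analogs unconditionally.

The place of multiple zeta values modulo $\zeta(2)$ is taken by
$$
\cR=\cZ[P]\big/\bigl(E_2-P^2,\ E_4-P^4,\ E_6-P^6\bigr),
$$
where the indeterminate $P$ stands for $p$. We write $\cR_k$ for the image of $\sum_jP^j\cZ_{k-j}$.

To define the symmetric values, take noncommuting variables $X_1,X_2,\ldots$, and put $X_\bs=X_{s_1}\cdots X_{s_l}$, $c=1+X_1$ and
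$$
F_k(u)=\frac{e^{(k-1)u}}{(1-e^u)^k},\qquad F(u)=1+\sum_{k\ge1}X_kF_k(u).
$$
The product
\begin{equation}\label{defY}
Y(u)=\lim_{N\to\infty}F(u+\log q)F(u+2\log q)\cdots F(u+N\log q)\,c^{-h_{N+1}(1)}
\end{equation}
is a power series in $u$ and the $X_k$ with coefficients in $\cZ$. There is a unique factorization
\begin{equation}\label{fact}
F(u)Y(u)=L(u)\Bigl(1+\sum_{k\ge1}X_k^*\,P^kF_k(Pu)\Bigr)
\end{equation}
in which $L$ has no pole at $u=0$ and the $X_k^*$ do not depend on $u$ (see Section \ref{sec2}). We define the \emph{symmetric multiple $q$-zeta values} $\zS(\bs)\in\cR[[u]]$ by
\begin{equation}\label{defS}
\sum_\bs\zS(\bs)X_\bs=Y(0)\,L(u)^{-1}.
\end{equation}
The definition is suggested by the identity $\sum_\bs h_n(\bs)X_\bs=Y(0)c^n(F(u)Y(u))^{-1}$, valid for $|q|<1$ and $e^u=q^n$. One keeps only the regular part of $FY$ at $u=0$.

\begin{theorem}\label{T1}
Let $m\ge1$. Let $W(P,T,Q;\omega)$ be a polynomial with rational coefficients in $P,T,Q$ and variables $\omega(\bs)$ labelled by indices. The following are equivalent:
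\begin{itemize}
\item[i)] $W(p,q^p,q;h_p)\equiv0\pmod{[p]_q^m}$ for all but finitely many primes $p$;
\item[ii)] $W(n,q^n,q;h_n)\equiv0\pmod{\Phi_n(q)^m}$ for all $n\ge1$;
\item[iii)] $W(P,e^u,Q;\zS)\equiv0\pmod{u^m}$ in $\cR[Q][[u]]$.
\end{itemize}
\end{theorem}

In iii), $Q$ remains an indeterminate. The next result is a $q$-analog of Yasuda's theorem \cite{Ya} that symmetric values span all multiple zeta values.

\begin{theorem}\label{T2}
The space $\cR_k$ is spanned by the elements $P^j\zS(\bs)|_{u=0}$ with $j+w(\bs)\le k$. For every $m\ge1$, the $\Q$-subalgebra of
$$
\prod_p\Q[q]/([p]_q^m)\Big/\bigoplus_p\Q[q]/([p]_q^m)
$$
generated by $p$, $q^p$ and the $h_p(\bs)$ is isomorphic to $\cR[u]/(u^m)$, by
$$
p\mapsto P,\qquad q^p\mapsto e^u,\qquad h_p(\bs)\mapsto\zS(\bs).
$$
\end{theorem}

By a \emph{linear form of weight $k$} we mean an expression
$$
\Lambda(n)=\sum_{j+w(\bs)\le k}\alpha_{j,\bs}\,n^j(1-q)^{k-w(\bs)}H^q_{n-1}(\bs),\qquad\alpha_{j,\bs}\in\Q.
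$$
This is the shape of the relations studied in \cite{TT}.

\begin{theorem}[Lifting]\label{T3}
Let $\Lambda_i$, $0\le i<m$, be linear forms of weight $k+i$ such that $\sum_{i<m}[p]_q^i\Lambda_i(p)\equiv0\pmod{[p]_q^m}$ for all large primes $p$. Then there are linear forms $\Lambda_i$ of weight $k+i$, $i\ge m$, such that
$$
\sum_{i<r}[n]_q^i\,\Lambda_i(n)\equiv0\pmod{\Phi_n(q)^r}\qquad\text{for all }r\ge1,\ n\ge2.
$$
\end{theorem}

Putting $q=1$ shows that Rosen's conjecture holds for every congruence that comes from such a $q$-congruence. We also obtain the number of independent sums in terms of $\cZ$.

\begin{corollary}\label{C4}
Let $d_k$ be the dimension of the space of linear forms of weight $k$, modulo those that are divisible by $[p]_q$ for all large $p$. Then
$$
\sum_{k\ge0}d_kx^k=\frac{(1-x^2)(1-x^4)(1-x^6)}{1-x}\sum_{k\ge0}(\dim\cZ_k)\,x^k.
$$
Moreover, the space of finite multiple zeta values of weight $k$ is a quotient of
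$\cZ_k/(\cZ_{k-1}+E_2\cZ_{k-2}+E_4\cZ_{k-4}+E_6\cZ_{k-6})$.
\end{corollary}

We do not compute $\dim\cZ_k$. By \cite{HMW}, $\cZ$ is the algebra considered in Okounkov's dimension conjecture \cite{Ok}.

The proofs rest on one reciprocity law, Theorem \ref{rec}, which is obeyed both by the $q$-series and by the finite sums near roots of unity. Its period function generates an algebraic group, and we identify both algebras in terms of this group. In depth one, laws of this kind are due to Bettin and Conrey \cite{BC}, and they fit into Zagier's theory of quantum modular forms \cite{Za}. Our period function comes from a noncommutative version of Faddeev's quantum dilogarithm \cite{Fa}. The integrals that define it resemble those in Takeyama's deformation of multiple zeta values \cite{Ta}. The factorization \eqref{fact} is a Birkhoff decomposition, used as in the renormalization of Connes and Kreimer \cite{CK}. Deducing lifting from a spanning theorem follows the classical pattern, for which see \cite{Se}. A different symmetrization, for multiple Eisenstein series, is studied in \cite{HST}.

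\section{Preliminary results about generating series}\label{sec2}

For a commutative $\Q$-algebra $K$, let $A=K\langle\!\langle X_1,X_2,\ldots\rangle\!\rangle$, and let $I$ be the ideal of series without constant term. The monomial $X_\bs u^j$ has weight $w(\bs)+j$. Analytic statements about $A$-valued functions refer to the coefficient of each word $X_\bs$. The coefficients of $c^\beta=\exp(\beta\log c)$ are polynomials in $\beta$. We write $e(z)=e^{2\pi iz}$ and $q=e(\tau)$, and put
$$
\bH_n(\tau)=\sum_\bs h_n(\bs)X_\bs=F(2\pi i\tau)F(4\pi i\tau)\cdots F(2(n-1)\pi i\tau).
$$
Since $F_aF_b=F_{a+b}+F_{a+b-1}$, a product $h_n(\bs)h_n(\bs')$ is a linear combination, independent of $n$, of sums $h_n$ of weight at most $w(\bs)+w(\bs')$. This is the quasi-shuffle product.

Let $\partial$ be the derivation of $A$ with $\partial X_1=0$ and $\partial X_k=(k-1)(X_k+X_{k-1})$ for $k\ge2$.

\begin{lemma}\label{LY}
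The limit \eqref{defY} exists for $|q|<1$ and small $u$. Its coefficients of weight at most $k$ span $\cZ_k$. If $y(\bs)$ denotes the coefficient of $X_\bs$ in $Y(0)$, then
\begin{gather}
dY/du=\partial Y,\label{cov}\\
\log\sum_{d\ge0}y(\{1\}^d)X_1^d=\sum_{j\ge2}\frac{(-1)^{j-1}}{j}X_1^j\sum_{i=2}^j\binom{j-1}{i-1}y(i),\label{newton}\\
E_k=1-\frac{2k\,(k-2)!}{B_k}\,[X_2u^{k-2}]\,Y\qquad(k=2,4,6).\label{eis}
\end{gather}
\end{lemma}

\begin{proof}
We have $F(u+j\log q)=c+O(|q|^j)$, the powers $c^{\pm j}$ grow polynomially, and $h_{N+1}(1)-N$ converges. So the limit exists. For admissible $\bs$, clearly $y(\bs)=\zeta_q(\bs)$.

By the quasi-shuffle product and induction on the number of final ones, every $h_n(\bs)$ is a polynomial in $h_n(1)$ whose coefficients are combinations of admissible sums of weight at most $w(\bs)$. The same then holds for the coefficient of $X_\bs$ in $\bH_nc^{-h_n(1)}$. Admissible sums converge exponentially and $h_n(1)=n+O(1)$. Hence only the constant term of this polynomial contributes to the limit, and $y(\bs)\in\cZ_{w(\bs)}$.

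From $F_k'=(k-1)F_k+kF_{k+1}$ we get $dF/du=\partial F$, which gives \eqref{cov}. So the coefficient of $X_\bs u^j$ lies in $\cZ_{w(\bs)+j}$. For \eqref{newton}, put $X_k=0$ for $k\ge2$, take the logarithm of \eqref{defY}, and use $F_1^j=\sum_i\binom{j-1}{i-1}F_i$. Finally, the coefficient of $X_2$ in $Y$ is $\sum_{j,k\ge1}jq^{jk}e^{ju}$, which gives \eqref{eis}.
\end{proof}

\begin{lemma}\label{LB}
Let $P\in K$ and $R\in1+I[[u]]$. There are unique $L\in1+I[[u]]$ and $X_k^*\in I$, each word occurring in only finitely many $X_k^*$, such that
\begin{equation}\label{birk}
F(u)R(u)=L(u)\Bigl(1+\sum_kX_k^*P^kF_k(Pu)\Bigr).
\end{equation}
Give $P$ weight $1$, and give each coefficient of $R$ the weight of its monomial.
\begin{itemize}
\item[a)] The coefficients of weight $d$ in $L$, and of weight $k+d$ in $X_k^*$, are universal polynomials over $\Q$ of weight at most $d$ in $P$ and the coefficients of $R$. Moreover, $X_k^*=X_k+(\text{weight}>k)$.
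\item[b)] Let $P=1$ and $R=1+R_d+(\text{weight}>d)$, with $R_d$ homogeneous of weight $d$. Then $L=1+L_d+(\text{weight}>d)$ and $X_k^*=X_k+\xi_k+(\text{weight}>k+d)$, where
\begin{equation}\label{lin}
fR_d=L_df+\sum_k\xi_k(-u)^{-k},\qquad f=1+\sum_kX_k(-u)^{-k}.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
We have $P^kF_k(Pu)\in(-u)^{-k}(1+u\Q[P][[u]])$. So every Laurent series is uniquely the sum of a power series and a linear combination of these functions. This solves \eqref{birk} uniquely, by induction on the length of words.

Now replace $F_k(u)$ on the left by $\hbar^kF_k(\hbar u)$, where $\hbar$ is a new parameter of weight $1$. The equation becomes invariant under rescaling by weights. Hence the polynomials in a) are homogeneous of weight $d$ in $\hbar$, $P$ and the coefficients of $R$. They vanish for $d<0$, and for $d=0$ they can be computed at $\hbar=P=0$, $R=1$. Taking $\hbar=1$ proves a).

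For $P=\hbar$ and $R=1$ the solution is $L=1$, $X_k^*=X_k$. By homogeneity, the first corrections in b) are linear in $R_d$ and independent of $P$ and $\hbar$. Taking $P=\hbar=0$ gives \eqref{lin}.
\end{proof}

With $L$ as in \eqref{birk}, put
$$
Z(P,R;u)=R(0)L(u)^{-1}.
$$
The series \eqref{defS} is $Z(P,Y;u)$. By the two lemmas,
\begin{equation}\label{wt}
[u^j]\,\zS(\bs)\in\cR_{w(\bs)+j}.
\end{equation}

\begin{example}
Let $\epsilon=\sum_{n\ge1}n^2q^n/(1-q^n)\in\cZ_3$. Comparing the coefficients of $X_1$, $X_2$ and $X_1X_2$ in \eqref{fact}, and using $E_2=P^2$, we find
\begin{gather*}
\zS(1)=\frac{P-1}2-\frac{P^2-1}{24}u+O(u^2),\qquad
\zS(2)=-\frac{P^2-1}{12}-\epsilon u+O(u^2),\\
\zS(1,2)=\frac32\epsilon-\frac{(P-2)(P^2-1)}{48}+O(u).
\end{gather*}
Here $u$ corresponds to $-(1-q)[p]_q$ modulo $[p]_q^2$. By Theorem \ref{T1}, the first formula is the $q$-Wolstenholme congruence of \cite{SP}. The other two give, modulo $[p]_q^2$,
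$$
H^q_{p-1}(2)\equiv-\frac{p^2-1}{12}(1-q)^2+\frac23[p]_q\Bigl(H^q_{p-1}(1,2)+\frac{(p-2)(p^2-1)}{48}(1-q)^3\Bigr).
$$
\end{example}

We next form a group. Let $\Gamma$ be the set of pairs $g=(\lambda,R)$ with $\lambda\in K^\times$ and $R\in1+I[[u]]$. Apply Lemma \ref{LB} with $P=\lambda$, and let $\varphi$ be the automorphism $X_k\mapsto\lambda^kX_k^*$ of $A$. Then
\begin{equation}\label{dress}
F(u)R(u)=L(u)\,\varphi(F)(\lambda u).
\end{equation}
We let $g$ act linearly on $A[[u]]$ by
$$
(g\cdot y)(u)=R(u)\,\varphi(y)(\lambda u).
$$
The action is faithful. It multiplies a monomial of weight $k$ by $\lambda^k$, up to terms of higher weight.

Apply $\varphi_1$ to equation \eqref{dress} for $g_2$ and replace $u$ by $\lambda_1u$. This shows that the composite of $g_1$ and $g_2$ is again such an operator, with
\begin{equation}\label{comp}
\lambda=\lambda_1\lambda_2,\quad R=g_1\cdot R_2,\quad\varphi=\varphi_1\varphi_2,\quad L(u)=L_1(u)\,\varphi_1(L_2)(\lambda_1u).
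\end{equation}
The equation $g_1\cdot R_2=1$ is solvable, so $\Gamma$ is a group. We identify the subgroup $\Gamma_1=\{\lambda=1\}$ with $1+I[[u]]$. Its action on this set is then left multiplication. We write $Z(g;u)=Z(\lambda,R;u)$.

Fix $M$. By Lemma \ref{LB}, $R$ modulo weight $>M$ determines $L$ modulo weight $>M$ and $\varphi(X_k)$ modulo weight $>M+k$. So $\Gamma$ truncates to a linear algebraic group of triangular matrices, in which $\Gamma_1$ is unipotent.

We shall also use the following standard fact.

\begin{lemma}\label{LU}
Let $a(w)$ be holomorphic and of polynomial growth on $\re w\ge1$. Then $a=0$ in each of the following cases:
\begin{itemize}
\item[a)] $a$ vanishes at distinct points $w_j$ of a horizontal half-line, with $\sum1/|w_j|=\infty$;
\item[b)] $a(1+iy)$ decays exponentially as $y\to+\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
Dividing by a power of $w$, we may assume that $a$ is bounded. A nonzero bounded function on a half-plane satisfies the Blaschke condition, and $\int\log|a(1+iy)|\,dy/(1+y^2)>-\infty$; see \cite{Ko}.
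\end{proof}

\section{Reciprocity for multiple $q$-harmonic sums}

For $\im\tau>0$ put $\tY(\tau)=Y(u)\,c^{uE_2/12}\in\Gamma_1$. The extra factor does not affect \eqref{eis}. Hence the coefficients of $\tY$ of weight at most $k$ also span $\cZ_k$.

\begin{theorem}\label{rec}
There is a holomorphic map $\tau\mapsto\Psi(\tau)=(1/\tau,R_\tau)\in\Gamma(\C)$ on $\re\tau>0$, with associated data $\varphi_\tau$ and $L_\tau$, such that $\varphi_\tau(c)=c^{1/\tau}$ and the following hold.
\begin{itemize}
\item[a)] Each coefficient of $R_\tau$ has polynomial growth in $\tau$ on $\re\tau\ge1$, and in $1/\tau$ on $\re(1/\tau)\ge1$.
\item[b)] If also $\im\tau>0$, then $\tY(\tau)=\Psi(\tau)\cdot\tY(-1/\tau)$.
\item[c)] Let $a,n$ be coprime positive integers and $t=2\pi i(n\tau-a)$. Then, as Taylor series at $\tau=a/n$,
$$
\bH_n(\tau)=R_\tau(0)\,\varphi_\tau\bigl(\bH_a(-1/\tau)\bigr)\,L_\tau(t)^{-1}.
$$
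\end{itemize}
\end{theorem}

The proof is independent of Sections \ref{sec4}--\ref{sec6} and is postponed to Section \ref{sec7}.

\section{The algebra $\cR$}\label{sec4}

In Sections \ref{sec4}--\ref{sec6} we fix $M\ge6$ and work over $\C$, modulo weight $>M$. Let $\cZ^{(M)}$ be the algebra generated by $\cZ_M$, and let $\cR^{(M)}$ be the quotient of $\cZ^{(M)}[P]$ by the three relations $E_k=P^k$. Then $\cR$ is the direct limit of the $\cR^{(M)}$.

Let $\cY\subset\Gamma_1$ be the Zariski closure of $\{\tY(\tau):\im\tau>0\}$. Rational $q$-series that are linearly independent over $\Q$ remain so over $\C$. Hence $\cO(\cY)=\cZ^{(M)}\otimes\C$. Let $G\subset\Gamma$ be the smallest closed subgroup containing every $\Psi(\tau)$, and let $U=G\cap\Gamma_1$. Then $\lambda$ identifies $G/U$ with $\C^\times$, and $\varphi(c)=c^\lambda$ throughout $G$.

\begin{lemma}\label{LD}
The variety $\cY$ is stable under $G$. There is a regular function $\kappa$ on $G$ such that, for $g\in G$ and $y\in\cY$,
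$$
E_2(gy)=\lambda^2E_2(y)+\kappa(g),\qquad E_4(gy)=\lambda^4E_4(y),\qquad E_6(gy)=\lambda^6E_6(y).
$$
It satisfies
\begin{equation}\label{kappa}
\kappa(gg')=\kappa(g)+\lambda(g)^2\kappa(g'),\qquad\kappa(\Psi(\tau))=-\frac{12}{2\pi i\tau}.
\end{equation}
\end{lemma}

\begin{proof}
Let $W$ be a regular function on $\Gamma\times\Gamma_1$ with $W(\Psi(\tau),\tY(-1/\tau))=0$ for all $\tau$ in the first quadrant. Fix $\tau'$ in the upper half-plane. Since $\tY$ has period $1$, the function $w\mapsto W(\Psi(1/w),\tY(\tau'))$ vanishes at $w=j-\tau'$ for all large integers $j$. By Theorem \ref{rec}\,a) and Lemma \ref{LU}, it vanishes identically. Thus $W(\Psi(\tau),y)=0$ whenever $\re\tau>0$ and $y\in\cY$.

By Theorem \ref{rec}\,b), this applies to $W(g,y)=W_0(gy)$ for any $W_0$ vanishing on $\cY$. It also applies to the transformation laws of $E_4$ and $E_6$, and to
$$
E_2(\tau)=\tau^{-2}E_2(-1/\tau)-\frac{12}{2\pi i\tau}.
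$$
So the assertions hold for $g=\Psi(\tau)$. The elements $g$ that preserve $\cY$ and satisfy the three formulas, for some constant $\kappa(g)$, form a closed subgroup. This subgroup therefore contains $G$, and \eqref{kappa} follows.
\end{proof}

Put $G_0=\{g\in G:\kappa(g)=0\}$ and $U_0=G_0\cap U$. The element $\Psi(1)$ lies in $U$, and $\kappa(\Psi(1))\ne0$. Hence every $g\in G$ has a unique factorization
\begin{equation}\label{split}
g=\pi(g)\,\Psi(1)^\beta,\qquad\pi(g)\in G_0,\quad\beta\in\C.
\end{equation}
The map $\pi:G\to G_0$ is regular, and $\lambda:G_0\to\C^\times$ is surjective.

\begin{proposition}\label{PY}
There is a $U_0$-equivariant isomorphism $\cY\cong U_0\times\C^3$ whose second component is $(E_2,E_4,E_6)$.
\end{proposition}

\begin{proof}
The group $G/U=\C^\times$ acts on the ring of invariants $\cO(\cY)^U$. So this ring is spanned by functions $W$ with $W(gy)=\lambda^kW(y)$ for some integer $k$. For such a $W$, the function $W(\tY(\tau))$ is a convergent power series in $q$. By Theorem \ref{rec}\,b) it is a modular form of weight $k$. Together with Lemma \ref{LD}, this gives $\cO(\cY)^U=\C[E_4,E_6]$.

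As $\Gamma_1$ is unipotent, it is $U$-equivariantly isomorphic to the product of $U$ and an affine space (use a Malcev basis through the Lie algebra of $U$). The $U$-stable subvariety $\cY$ is therefore isomorphic to $U\times\operatorname{Spec}\cO(\cY)^U=U\times\C^2$. By \eqref{split}, $U\cong U_0\times\C$. The function $E_2$ is $U_0$-invariant and equals $\beta\kappa(\Psi(1))$ plus a function on $\C^2$. So it can replace $\beta$ as a coordinate.
\end{proof}

Let $\cX=\operatorname{Spec}(\cR^{(M)}\otimes\C)$. By Proposition \ref{PY}, $\cX\cong U_0\times\C$, with coordinate $P$ on the second factor. In particular, $\cX$ is a smooth irreducible variety.

We describe a point of $\cX$ by a pair $(P,y)$, where $yc^{uP^2/12}\in\cY$. The coefficients of $y$ are then the images in $\cR^{(M)}$ of the coefficients of $Y$. So $y$ satisfies \eqref{cov} and \eqref{newton}, and the $\zS(\bs)$ are the coefficients of the function $Z(P,y;u)$ on $\cX$.

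\begin{corollary}\label{CX}
The group $G_0$ acts on $\cX$ by $g(P,y)=(\lambda P,g\cdot y)$. Inside $\C^\times\times\Gamma_1=\Gamma$, the dense open subset $\{P\ne0\}$ of $\cX$ is equal to $G_0$.
\end{corollary}

\begin{proof}
Since $\varphi(c)=c^\lambda$, we have $g\cdot(yc^{uP^2/12})=(g\cdot y)c^{u(\lambda P)^2/12}$. With Lemma \ref{LD}, this gives the action. Letting $q\to0$ shows that $(1,1)\in\cX$, and $g=(\lambda,R)$ sends this point to $(\lambda,R)$. Each fibre of $P$ is a single $U_0$-orbit, and $\lambda$ is surjective on $G_0$. So the orbit of $(1,1)$ is all of $\{P\ne0\}$.
\end{proof}

\section{Congruences modulo powers of $[p]_q$}\label{sec5}

Let $0<a\le n$ be coprime. Put $n_0=n$, $n_1=a$ and $n_{r+2}=j_rn_{r+1}-n_r$, where the integer $j_r$ is chosen so that $0<n_{r+2}\le n_{r+1}$. Let $r_0$ be the first index with $n_{r_0}=1$; then $n_r=1$ for all $r\ge r_0$. Define
$$
g(a/n)=\Psi(n_1/n_0)\Psi(n_2/n_1)\cdots\Psi(n_{r_0}/n_{r_0-1})\in G,\qquad g(1/1)=1.
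$$
The function $t=2\pi i(n\tau-a)$ is a local coordinate at $q=e(a/n)$, and $q^n=e^t$.

\begin{proposition}\label{Pev}
Let $K=\C[t]/(t^m)$. There is a point $\gamma\in G_0(K)$ such that $\gamma\equiv\pi(g(a/n))\pmod t$, $\lambda(\gamma)=n$, and
$$
Z(\gamma;t)=\bH_n(\tau)
$$
in all words $X_\bs$ with $w(\bs)+m\le M$.
\end{proposition}

\begin{proof}
Put $\tau_0=\tau$ and $\tau_{r+1}=j_r-1/\tau_r$, so that $\tau_r=n_{r+1}/n_r$ at $t=0$. Let
$$
g_r=\Psi(\tau_0)\cdots\Psi(\tau_{r-1})\in G(K),\qquad\lambda_r=\lambda(g_r)=(\tau_0\cdots\tau_{r-1})^{-1}.
$$
By induction,
\begin{equation}\label{tr}
2\pi i(n_r\tau_r-n_{r+1})=\lambda_rt.
\end{equation}
Apply Theorem \ref{rec}\,c) repeatedly, using \eqref{comp}, \eqref{tr} and the periodicity of $\bH_n$. Since $\bH_1=1$, we obtain
\begin{equation}\label{Zr}
\bH_n(\tau)=Z(g_r;t)\qquad(r\ge r_0).
\end{equation}
By \eqref{kappa} and \eqref{tr},
$$
\frac t{12}\bigl(\kappa(g_{r+1})-\kappa(g_r)\bigr)=-\frac{\lambda_r^2t}{2\pi i\tau_r}=n_{r+1}\lambda_{r+1}-n_r\lambda_r.
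$$
Summing over $r$ gives
\begin{equation}\label{lr}
\lambda(g_r)=n+\frac t{12}\kappa(g_r)\qquad(r\ge r_0).
\end{equation}

We claim that $g_r$ is a polynomial in $r$ for $r\ge r_0$. In this range \eqref{tr} reads $\tau_r=1+\lambda_rt/(2\pi i)$, so $\lambda_{r+1}^{-1}=\lambda_r^{-1}+t/(2\pi i)$. Therefore $\tau_r\in K$ is a polynomial in $r$ and is congruent to $1$ modulo $t$. It follows that $\Psi(\tau_r)=1+B(r)$, where $B(r)$ is a polynomial in $r$. Its values are triangular matrices with diagonal divisible by $t$, and these form a nilpotent algebra. Thus
$$
g_r=g_{r_0}\sum_{k\ge0}\ \sum_{r_0\le i_1<\cdots<i_k<r}B(i_1)\cdots B(i_k),
$$
with $k$ bounded independently of $r$. This proves the claim.

The equations of $G$, as well as \eqref{Zr} and \eqref{lr}, are now polynomial identities in $r$. They remain valid when $r$ is replaced by any $\rho\in K$. Modulo $t$ we have $g_r=g(a/n)\Psi(1)^{r-r_0}$, so $\kappa(g_r)$ is linear in $r$ modulo $t$, with nonzero slope. By Hensel's lemma, $\kappa(g_\rho)=0$ for some $\rho\in K$. We take $\gamma=g_\rho$.
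\end{proof}

\begin{lemma}\label{Ldense}
Let $W=\sum_jW_jQ^j\in\cO(G)[Q]$. Suppose that $\sum_jW_j(g(a/p))\,e(ja/p)=0$ for all large primes $p$ and all $0<a<p$. Then $W=0$.
\end{lemma}

\begin{proof}
Fix coprime integers $0<b\le a$. For a prime $p>a$ with $p\equiv-b\pmod a$, we have $g(a/p)=\Psi(a/p)g(b/a)$. Consider
$$
w\longmapsto\sum_je(j/w)\,W_j\bigl(\Psi(1/w)g(b/a)\bigr).
$$
This function has polynomial growth on $\re w\ge1$ and vanishes at $w=p/a$ for all large such $p$. The reciprocals of these primes have a divergent sum, by Dirichlet's theorem. Lemma \ref{LU}\,a) therefore gives
$$
\sum_je(j\tau)\,W_j\bigl(\Psi(\tau)g(b/a)\bigr)=0\qquad(\re\tau>0).
$$
Each $W_j(\Psi(\tau)g(b/a))$ has polynomial growth on $\re\tau\ge1$. If they were not all zero, the first nonzero one would decay exponentially as $\tau\to1+i\infty$. This contradicts Lemma \ref{LU}\,b).

So, for every $j$ and $\tau$, the function $g\mapsto W_j(\Psi(\tau)g)$ vanishes at every $g(b/a)$. It thus satisfies the hypothesis of the lemma, and the argument can be repeated. By induction, $W_j$ vanishes at all products $\Psi(\sigma_1)\cdots\Psi(\sigma_l)g(1/1)$ with $l\ge1$. The Zariski closure of a nonempty subsemigroup of an algebraic group is a subgroup. Hence these products are dense in $G$, and $W_j=0$.
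\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Take $M$ large, and write
$$
W(P,e^u,Q;\zS)\equiv\sum_{j<m}W^{(j)}u^j\pmod{u^m},\qquad W^{(j)}\in\cR^{(M)}[Q].
$$
By Corollary \ref{CX}, the point $\gamma$ of Proposition \ref{Pev} is a $K$-point of $\cX$ with $P=n$. Evaluating there, we obtain
\begin{equation}\label{eval}
W(n,q^n,q;h_n)\equiv\sum_{j<m}W^{(j)}(\gamma,q)\,t^j\pmod{t^m}.
\end{equation}

If iii) holds, then all $W^{(j)}$ vanish once $M$ is large enough. The left side of \eqref{eval} then vanishes to order $m$ at every primitive $n$th root of unity, which is ii). Clearly ii) implies i).

Assume i), and suppose that $j<m$ is the least index with $W^{(j)}\ne0$. By \eqref{eval}, $W^{(j)}(\pi(g(a/p)),e(a/p))=0$ for all large $p$ and all $0<a<p$. Lemma \ref{Ldense}, applied to $W^{(j)}\circ\pi$, shows that $W^{(j)}$ vanishes on $G_0$. Since $G_0$ is dense in the variety $\cX$, we get $W^{(j)}=0$, a contradiction.
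\end{proof}

\section{Lifting of $q$-congruences}\label{sec6}

Let $\partial_0$ be the derivation with $\partial_0X_1=0$ and $\partial_0X_k=(k-1)X_{k-1}$. It is the part of $\partial$ that lowers the weight.

\begin{lemma}\label{Lstab}
Let $R_d\in I[u]$ be homogeneous of weight $d$, and define $L_d$ and $\xi_k$ by \eqref{lin}. If $dR_d/du=\partial_0R_d$, $\xi_1=0$ and $R_d(0)=L_d(0)$, then $R_d$ is a multiple of $X_1^d$.
\end{lemma}

\begin{proof}
Put $x_k=(-1)^kX_k$, so that $f=1+\sum x_ku^{-k}$ and $\partial_0x_k=-(k-1)x_{k-1}$. By \eqref{lin}, $L_d$ is the polynomial part in $u$ of $fR_df^{-1}$. The derivation $d/du-\partial_0$ kills $f$ and $R_d$, and it commutes with taking the polynomial part. So it kills $R_d-L_d$. As this polynomial vanishes at $u=0$, it is zero. Now \eqref{lin} and $\xi_1=0$ show that the commutator $[f,R_d]$ is $O(u^{-2})$.

Write $R_d=\sum_{j\le b}r_ju^j$ with $r_b\ne0$. The coefficient of $u^{b-1}$ in the commutator gives $[x_1,r_b]=0$. Hence $r_b=\alpha x_1^{d-b}$ with $\alpha\ne0$. Suppose that $b\ge1$. The coefficient of $u^{b-2}$ gives $[x_1,r_{b-1}]+[x_2,r_b]=0$, and so
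$$
r_{b-1}=\alpha\sum_{i+i'=d-b-1}x_1^ix_2x_1^{i'}+\alpha'x_1^{d-b+1}.
$$
The relation $br_b=\partial_0r_{b-1}$ then becomes $b\alpha=-(d-b)\alpha$, which is impossible. Thus $b=0$.
\end{proof}

We need a grading. The surjection $\lambda:G_0\to\C^\times$ has unipotent kernel, so it has a homomorphic section $\theta$. Define the degree of a function on $\cY$ or $\cX$ by $W(\theta(\lambda)x)=\lambda^kW(x)$.

The operator $\theta(\lambda)$ is triangular, with diagonal entries $\lambda^{\text{weight}}$. So each coordinate of weight $k$ becomes homogeneous of degree $k$ after adding coordinates of lower weight and a constant. Consequently, the functions of weight at most $k$ on $\cY$ or $\cX$ are exactly the sums of homogeneous functions of degree at most $k$. By Lemma \ref{LD} and Corollary \ref{CX}, the functions $P,E_2,E_4,E_6$ are homogeneous of degrees $1,2,4,6$.

The Lie algebra $\mathfrak u$ of $U_0$ is graded as well, by $\theta(\lambda)\psi\theta(\lambda)^{-1}=\lambda^d\psi$. If $\psi\neq0$ has degree $d$, then triangularity gives
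\begin{equation}\label{lead}
\psi\cdot1=R_d+(\text{weight}>d)
\end{equation}
with $R_d\ne0$ homogeneous of weight $d$. Differentiation along $\psi$ lowers the degree of a function on $\cX$ by $d$.

\begin{proof}[Proof of Theorem \ref{T2}]
Let $k\le M$, and abbreviate $z(\bs)=\zS(\bs)|_{u=0}$. Let $\psi\in\mathfrak u$ be nonzero of degree $d$, with leading term \eqref{lead}. By \eqref{comp},
$$
Z(gx;0)=R(0)\,\varphi(Z(x;0))\,L(0)^{-1}\qquad(g=(\lambda,R)\in G_0)
$$
for $x\in G_0$, and hence for all $x\in\cX$. We differentiate along $\psi$ and use Lemma \ref{LB}\,b). For $w(\bs)=d$, the derivative $\psi z(\bs)$ is a constant, namely the coefficient of $X_\bs$ in $R_d(0)-L_d(0)$.

We claim that these constants are not all zero. Suppose that they are. The group $U_0$ is the fibre of $\cX$ over $P=1$, so its points satisfy \eqref{cov} and \eqref{newton}. They also satisfy $\varphi(c)=c$. Linearizing \eqref{cov} and $\varphi(c)=c$ at the identity gives $dR_d/du=\partial_0R_d$ and $\xi_1=0$. By Lemma \ref{Lstab}, $R_d=\alpha X_1^d$. The linearization of \eqref{newton} expresses $\alpha$ through the coefficients of $X_2,\ldots,X_d$ in $\psi\cdot1$ at $u=0$, and these vanish. So $R_d=0$, a contradiction.

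Let $o\in\cX$ be the point where all homogeneous functions of positive degree vanish. The fibre $\{P=0\}$ is the free $U_0$-orbit of $o$, so its tangent space at $o$ is $\mathfrak u$. Let $\bar z(\bs)$ be the component of $z(\bs)$ of degree $w(\bs)$. By the claim, the differentials of $P$ and the $\bar z(\bs)$, $1\le w(\bs)\le M$, span the cotangent space of $\cX$ at $o$. By the graded Nakayama lemma, these functions generate $\cO(\cX)$.

It follows by induction on $k$ that every function of weight at most $k$ is a polynomial of weight at most $k$ in $P$ and the $z(\bs)$. This spanning statement descends from $\C$ to $\Q$. By Theorem \ref{T1}, the $z(\bs)$ obey the quasi-shuffle product, so the polynomial may be taken linear in the $z(\bs)$. This proves the first assertion.

By Theorem \ref{T1}, the map in the second assertion is a well-defined injective homomorphism. Its image contains $e^u$, hence $u$, and it surjects onto $\cR$ modulo $u$. So the image is all of $\cR[u]/(u^m)$.
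\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
To a linear form $\Lambda$ attach $\Lambda^{\mathcal S}=\sum\alpha_{j,\bs}P^j\zS(\bs)$. After division by $(1-q)^k$, the sum $\sum_{i<r}[n]_q^i\Lambda_i(n)$ corresponds under Theorem \ref{T1} to
$$
\Sigma_r=\sum_{i<r}(1-e^u)^i\Lambda_i^{\mathcal S}.
$$
The hypothesis says that $\Sigma_m\equiv0\pmod{u^m}$. Suppose that $\Sigma_r\equiv0\pmod{u^r}$ for some $r\ge m$. By \eqref{wt}, the coefficient of $u^r$ in $\Sigma_r$ lies in $\cR_{k+r}$. By Theorem \ref{T2}, there is a form $\Lambda_r$ of weight $k+r$ for which this coefficient equals $(-1)^{r+1}\Lambda_r^{\mathcal S}|_{u=0}$. Then $\Sigma_{r+1}\equiv0\pmod{u^{r+1}}$. We continue by induction and apply Theorem \ref{T1} once more.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C4}]
Theorems \ref{T1} and \ref{T2} give $d_k=\dim\cR_k$. By Proposition \ref{PY}, the elements $E_j-P^j$, $j=2,4,6$, form a homogeneous regular sequence in $\cO(\cY)[P]$. Comparing Hilbert series for $M\ge k$ gives the formula for $d_k$.

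Homogeneity also shows that $\cR_k/(\cR_{k-1}+P\cR_{k-1})$ is the stated quotient of $\cZ_k$. For large $p$, a linear form of weight $k$ defines an element of $\Z_{(p)}[q]/([p]_q)$, a ring that embeds in $\Q[q]/([p]_q)$. Putting $q=1$ maps these elements onto the finite multiple zeta values of weight $k$. The forms corresponding to $\cR_{k-1}+P\cR_{k-1}$ are multiples of $1-q$, so they map to zero.
\end{proof}

\section{Proof of Theorem \ref{rec}}\label{sec7}

Let $\re\tau>0$, and put $\sF(z)=F(2\pi iz)$. This function has period $1$ and poles only at integers. It tends exponentially to $c$ as $\im z\to+\infty$, and to $1$ as $\im z\to-\infty$. Set
$$
\mu=\max\bigl(1,\ 1/\re\tau,\ 1/\re(1/\tau)\bigr),\qquad\Omega=\{z:-\re\tau<\re z<1\}.
$$
Then $\mu^{-1}\le|\tau|\le\mu$. Moreover, $\mu\le|\tau|^2$ on $\re\tau\ge1$, and $\mu\le|\tau|^{-2}$ on $\re(1/\tau)\ge1$.

Consider functions that are holomorphic in $\tau$ and in $z$, with $z$ in a vertical strip. We call such a function \emph{small at $+i\infty$} if for every $\rho>0$ there is a constant $C$, independent of $\tau$, such that it is bounded by
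$$
C\mu^C(1+|\im z|)^C\min(1,e^{-\im z/\mu})
$$
at all points at distance at least $\rho/\mu$ from the boundary of the strip. Replacing $\im z$ by $-\im z$ defines \emph{small at $-i\infty$}. On $0<\re z<1$, the function $\sF-c$ is small at $+i\infty$ and $\sF-1$ is small at $-i\infty$.

\begin{lemma}\label{Lsolve}
Let $h$ be small at $\pm i\infty$ on $0<\re z<1$. There is a function $v$ on $\Omega$, small at the same end, such that $v(z-\tau)-v(z)=h(z)$ for $0<\re z<1$.
\end{lemma}

\begin{proof}
Consider the upper sign, and put $k(w)=\tau^{-1}(1-e(w/\tau))^{-1}$. On $0<\re w<\re\tau$ we have $\im(w/\tau)=\re(1/\tau)\im w+O(1)$, uniformly in $\tau$. Hence
$$
|k(w)|\le C\mu^C\min(1,e^{2\pi\im w/\mu})
$$
at distance at least $\rho/\mu$ from the boundary of this strip. For $z\in\Omega$ define
$$
v(z)=\int_{b-i\infty}^{b+i\infty}k(w-z)h(w)\,dw,\qquad0<b<1,\quad\re z<b<\re z+\re\tau.
$$
The integral does not depend on $b$, and it is holomorphic in $z$ and $\tau$.

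Let $\rho<1$, and let $z$ be at distance at least $\rho/\mu$ from the boundary of $\Omega$. Take $b=\max(\re z,0)+\rho/(2\mu)$. Then $w$ and $w-z$ stay at distance at least $\rho/(2\mu)$ from the boundaries of their strips. With $\eta=\im z$, we get
$$
|v(z)|\le C\mu^C\int_{-\infty}^\infty\min(1,e^{2\pi(y-\eta)/\mu})\,(1+|y|)^C\min(1,e^{-y/\mu})\,dy.
$$
Splitting the integral at $y=\eta$ shows that $v$ is small at $+i\infty$.

The kernel $k$ has period $\tau$ and residue $-1/(2\pi i)$ at $0$. So $v(z-\tau)$ and $v(z)$ are integrals of the same function along lines on opposite sides of $w=z$. The residue theorem gives the difference equation. For the lower sign, use the kernel $k-1/\tau$.
\end{proof}

\subsection{Construction of $\Psi$}
The equation $V(z-\tau)=\sF(z)V(z)c^{-1}$ can be written as
$$
V(z-\tau)-V(z)=(\sF-c)Vc^{-1}+c(V-1)c^{-1}-(V-1).
$$
The coefficient of a word on the right involves only coefficients of shorter words in $V$. By induction, Lemma \ref{Lsolve} yields a solution on $\Omega$ with $V-1$ small at $+i\infty$. Then $S(z)=V(z)c^{-z/\tau}$ satisfies
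\begin{equation}\label{S1}
S(z-\tau)=\sF(z)S(z).
\end{equation}
In the same way, \eqref{S1} has a solution $S^-$ with $S^--1$ small at $-i\infty$. Both extend meromorphically to $\C$ by \eqref{S1}.

The quotient $(S^-)^{-1}S$ has period $\tau$. It is holomorphic and of polynomial growth on closed substrips of $\Omega$, and $\Omega$ has width greater than $\re\tau$. Viewed as a function of $e(z/\tau)$, it has removable singularities at $0$ and $\infty$, so it is constant. Therefore $S$ tends to a constant at $-i\infty$.

Define $\sF'$ by
\begin{equation}\label{S2}
S(z)=S(z+1)\,\sF'(z).
\end{equation}
By \eqref{S1}, $\sF'$ has period $\tau$. It is holomorphic on $-\re\tau<\re z<0$. By \eqref{S1} and \eqref{S2},
\begin{equation}\label{S3}
\sF(z)S(z)=S(z+1-\tau)\,\sF'(z).
\end{equation}
So on $|\re z|<\min(1,\re\tau)$ the only possible pole of $\sF'$ is $z=0$. These two strips cover a fundamental domain for $\tau\Z$, and $\sF'$ has polynomial growth there. Each coefficient of $\sF'$ is therefore a rational function of $e(z/\tau)$, with no pole except at $1$.

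From the behaviour of $S$ at the two ends, $\sF'$ tends to $c^{1/\tau}$ at $+i\infty$ and to $1$ at $-i\infty$. Hence
$$
\sF'(z)=1+\sum_kX_k'F_k(2\pi iz/\tau),\qquad1+X_1'=c^{1/\tau}.
$$
Put $u=2\pi iz$ and compare \eqref{S3} with \eqref{dress}. The element $(1/\tau,S)$ of $\Gamma$ has
$$
\varphi(X_k)=X_k',\qquad L=S(z+1-\tau),\qquad\varphi(c)=c^{1/\tau}.
$$

Let $\beta$ be the coefficient of $X_1$ in $S(0)$. We define $R_\tau(u)=S(z)c^{-\beta}$. Replacing $S$ by $Sc^{-\beta}$ replaces $\sF'$ by $c^\beta\sF'c^{-\beta}$. It preserves \eqref{S1}--\eqref{S3} and the equation $\varphi(c)=c^{1/\tau}$. By Cauchy's estimate on the circle $|z|=1/(2\mu)$, the coefficients of $R_\tau$ are holomorphic in $\tau$ and are $O(\mu^C)$. This proves a).

\subsection{Proof of b)}
Let $\im\tau>0$, and put
$$
Y^0(\tau;z)=\lim_{N\to\infty}\sF(z+\tau)\cdots\sF(z+N\tau)\,c^{-N}.
$$
This function has period $1$, tends exponentially to $1$ as $\im z\to+\infty$, and satisfies
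\begin{equation}\label{Y0}
Y^0(\tau;z-\tau)=\sF(z)Y^0(\tau;z)c^{-1}.
\end{equation}
It is the only function with these three properties, as one sees by iterating \eqref{Y0}.

Take $S$ and $\varphi$ before the normalization by $c^{-\beta}$, and put $Y'(z)=\varphi(Y^0(-1/\tau;z/\tau))$. Then $Y'$ has period $\tau$, and $Y'(z+1)=\sF'(z)Y'(z)c^{-1/\tau}$. By \eqref{S1} and \eqref{S2}, the function
$$
S(z)Y'(z)c^{z/\tau}=V(z)\,c^{-z/\tau}Y'(z)c^{z/\tau}
$$
has period $1$ and satisfies \eqref{Y0}. The right side tends exponentially to $1$ at $+i\infty$ in a substrip of $\Omega$ of width $1$. So this function equals $Y^0(\tau;z)$.

The series $Y=Y(\tau;u)$ of \eqref{defY} differs from $Y^0$ by a constant power of $c$ on the right. Hence
$$
Y(\tau;u)=R_\tau(u)\,\varphi_\tau\bigl(Y(-1/\tau;u/\tau)\bigr)\,c^{u/(2\pi i\tau)}\,c^{\beta'}
$$
for some $\beta'$ independent of $u$. At $u=0$, the coefficient of $X_1$ vanishes in $Y$ and in $R_\tau$, so $\beta'=0$. Now multiply on the right by $c^{uE_2(\tau)/12}$, and use $\varphi_\tau(c)=c^{1/\tau}$ together with
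$$
\frac1{2\pi i\tau}+\frac{E_2(\tau)}{12}=\frac{E_2(-1/\tau)}{12\tau^2}.
$$
This gives b).

\subsection{Proof of c)}
Now let $S$ and $\sF'$ be normalized, and put $\delta=n\tau-a$. By \eqref{S1},
$$
S(z)=\sF(z+\tau)\cdots\sF(z+(n-1)\tau)\,S(z+\delta+a-\tau).
$$
The $\tau$-periodicity of $\sF'$ gives $\sF'(z+\delta+j)=\sF'(z+j-a)$. Applying \eqref{S2} $a-1$ times, we therefore get
$$
S(z+\delta+1-\tau)=S(z+\delta+a-\tau)\,\sF'(z-1)\sF'(z-2)\cdots\sF'(z-a+1).
$$
Combining the two formulas,
$$
\sF(z+\tau)\cdots\sF(z+(n-1)\tau)=S(z)\,\sF'(z-1)\cdots\sF'(z-a+1)\,S(z+\delta+1-\tau)^{-1}.
$$
Since $a$ and $n$ are coprime, every factor is holomorphic near $(z,\tau)=(0,a/n)$. At $z=0$ the left side is $\bH_n(\tau)$. The product of the $\sF'$ is $\varphi_\tau(\bH_a(-1/\tau))$, and $S(\delta+1-\tau)=L_\tau(t)$. This proves c) and completes the proof of Theorem \ref{rec}. \qed

\begin{thebibliography}{99}

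\bibitem{An} G.~E.~Andrews, \emph{$q$-analogs of the binomial coefficient congruences of Babbage, Wolstenholme and Glaisher}, Discrete Math. 204 (1999).

\bibitem{BTT} H.~Bachmann, Y.~Takeyama, K.~Tasaka, \emph{Cyclotomic analogues of finite multiple zeta values}, Compos. Math. 154 (2018); arXiv:1707.05008.

\bibitem{BC} S.~Bettin, J.~B.~Conrey, \emph{Period functions and cotangent sums}, Algebra Number Theory 7 (2013).

\bibitem{Br} D.~M.~Bradley, \emph{Multiple $q$-zeta values}, J. Algebra 283 (2005).

\bibitem{CK} A.~Connes, D.~Kreimer, \emph{Renormalization in quantum field theory and the Riemann--Hilbert problem I}, Comm. Math. Phys. 210 (2000).

\bibitem{Di} K.~Dilcher, \emph{Determinant expressions for $q$-harmonic congruences and degenerate Bernoulli numbers}, Electron. J. Combin. 15 (2008).

\bibitem{Fa} L.~D.~Faddeev, \emph{Discrete Heisenberg--Weyl group and modular group}, Lett. Math. Phys. 34 (1995).

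\bibitem{HST} T.~Hara, K.~Sakugawa, K.~Tasaka, \emph{Symmetric multiple Eisenstein series}, arXiv:2601.13626.

\bibitem{HHT} Kh.~Hessami Pilehrood, T.~Hessami Pilehrood, R.~Tauraso, \emph{Some $q$-congruences for homogeneous and quasi-homogeneous multiple $q$-harmonic sums}, arXiv:1406.4022.

\bibitem{HMW} M.~Hirose, T.~Maesaka, T.~Watanabe, \emph{A unified proof of conjectures on the spaces of multiple $q$-zeta values}, arXiv:2605.28584.

\bibitem{Is} K.~Ishida, \emph{Duality formulas for $\widehat{\mathcal Q}$-multiple zeta values}, arXiv:2608.12041.

\bibitem{Ja} D.~Jarossay, \emph{Adjoint cyclotomic multiple zeta values and cyclotomic multiple harmonic values}, preprint.

\bibitem{KZ} M.~Kaneko, D.~Zagier, \emph{Finite multiple zeta values}, preprint.

\bibitem{Ko} P.~Koosis, \emph{Introduction to $H_p$ spaces}, 2nd ed., Cambridge Univ. Press, 1998.

\bibitem{Ma} T.~Maesaka, \emph{An analogue of Hirose's relation for finite multiple harmonic $q$-series at roots of unity}, arXiv:2608.09806.

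\bibitem{Ok} A.~Okounkov, \emph{Hilbert schemes and multiple $q$-zeta values}, Funct. Anal. Appl. 48 (2014).

\bibitem{OSY} M.~Ono, S.~Seki, S.~Yamamoto, \emph{Truncated $t$-adic symmetric multiple zeta values and double shuffle relations}, Res. Number Theory 7 (2021).

\bibitem{Ro15} J.~Rosen, \emph{Asymptotic relations for truncated multiple zeta values}, J. Lond. Math. Soc. 91 (2015).

\bibitem{Ro19} J.~Rosen, \emph{The completed finite period map and Galois theory of supercongruences}, Int. Math. Res. Not. (2019).

\bibitem{Se} S.~Seki, \emph{On the refined Kaneko--Zagier conjecture}, arXiv:2611.24933.

\bibitem{SP} L.-L.~Shi, H.~Pan, \emph{A $q$-analogue of Wolstenholme's harmonic series congruence}, Amer. Math. Monthly 114 (2007).

\bibitem{Ta} Y.~Takeyama, \emph{A new deformation of multiple zeta value}, arXiv:2406.19641.

\bibitem{TT} Y.~Takeyama, K.~Tasaka, \emph{Supercongruences of multiple harmonic $q$-sums and generalized finite/symmetric multiple zeta values}, arXiv:2012.07067.

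\bibitem{Ya} S.~Yasuda, \emph{Finite real multiple zeta values generate the whole space $Z$}, Int. J. Number Theory 12 (2016).

\bibitem{Za} D.~Zagier, \emph{Quantum modular forms}, in: Quanta of maths, Clay Math. Proc. 11, Amer. Math. Soc., 2010.

\bibitem{Zh07} J.~Zhao, \emph{Multiple $q$-zeta functions and multiple $q$-polylogarithms}, Ramanujan J. 14 (2007).

\bibitem{Zh13} J.~Zhao, \emph{On $q$-analog of Wolstenholme type congruences for multiple harmonic sums}, arXiv:1303.3060.

\end{thebibliography}

\end{document}
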